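\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\G}{\Gamma}
\newcommand{\vp}{\varphi}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\Op}{\mathcal{H}}
\newcommand{\fm}{\mathfrak{h}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\RR}{\mathbb{R}}
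\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Moving spectral edges of random elliptic operators are localized}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a periodic elliptic operator of any order, perturbed by local terms which are arbitrary $C^2$ functions of independent random variables with a H\"older continuous law. As the disorder grows, the almost sure spectrum expands. We prove Anderson and strong dynamical localization near every spectral edge which moves with non-zero speed. This holds at internal gaps as well as at the bottom of the spectrum, at any disorder, and without monotonicity, symmetry, unique continuation, or non-degeneracy of the band functions. Consequently, all edges outside a fixed set of energies of Hausdorff dimension at most $1/2$ are localized. The main tool is a deterministic Hardy-type inequality.
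\end{abstract}

\section{Introduction}

The spectrum of a periodic Hamiltonian consists of bands separated by gaps. When a random perturbation of strength $\e$ is added, the spectrum is almost surely a non-random set $\Sigma_\e$, which advances into the gaps as $\e$ increases. One expects the states at the advancing front to be produced by rare configurations of the disorder, and therefore to be localized. This expectation makes no reference to the nature of the perturbation, which may be a potential, a magnetic field, a displacement of atoms or a deformation of a boundary.

Borisov, Hoecker-Escuti and Veseli\'c \cite{BHV} estimated the expansion of $\Sigma_\e$ at its bottom, for small $\e$, for elliptic operators of any order and abstract perturbations. They did so as a step towards locating the region of localization, and left internal edges aside. The \emph{question of the present paper} is whether localization is as universal as the expansion itself: \emph{does the mere fact that an edge moves force localization near it?} Theorem~\ref{th:main} shows that it does. It follows that almost every energy in a gap, at the moment when it is reached by the spectrum, lies in a localized phase (Corollary~\ref{c:ae}).

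Let us describe earlier results. For potentials which depend monotonically on the random variables, localization at internal edges was obtained in \cite{BCH,KSS} for laws with thin tails, and in \cite{Ve}, using the Lifshitz tails of \cite{Kl99}, for non-degenerate band edges. Seelmann and T\"aufer \cite{ST} removed the non-degeneracy by means of quantitative unique continuation.

Much less is known without monotonicity. For single site potentials of changing sign, Klopp \cite{Kl95} and Hislop and Klopp \cite{HK} proved Wegner estimates below the unperturbed spectrum and, for small disorder, in its gaps. At the bottom of the spectrum, reflection symmetry was used to prove Lifshitz tails for such potentials \cite{KN} and localization for the displacement model \cite{KLNS}. Non-monotone lattice models at large disorder are treated in \cite{Kr,ESS}, and certain random magnetic fields in the plane in \cite{EH}.

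Three papers are closest to ours, and all three concern weak disorder. Klopp \cite{Kl02} proved localization for sign-changing potentials at simple non-degenerate band edges, under a condition on the first order perturbation. Ghribi, Hislop and Klopp \cite{GHK} did so for random vector potentials, assuming that a first order matrix is definite. Borisov, T\"aufer and Veseli\'c \cite{BTV} continued \cite{BHV} and proved localization at the bottom of the spectrum for abstract, non-overlapping perturbations of $-\Delta+V_0$, with $V_0$ depending only on a transversal variable, under further assumptions on the cell problem.

The usual route to edge localization is to identify the extremal configurations, at least approximately, and to deduce a Lifshitz tail. At an internal edge of a non-monotone model with strong disorder these configurations are unknown, and in our generality there need not be any Lifshitz tail. We argue differently. The resolvent at an energy in the gap is a convex function of the configuration, up to a quadratic error which is local in space. If the edge moves, then shrinking the whole configuration by a factor $1-\delta$ pushes the spectrum back by an amount of order $\delta$, which beats the error $\delta^2$. We shrink the configuration by a slowly varying factor and average over a one-parameter family of such deformations. This turns a statement about the single number $\e$ into an operator inequality which is local in space and valid for every configuration (Theorem~\ref{th:hardy}). An Agmon estimate and a percolation argument then give the decay of the Green function. The same convexity yields a Wegner estimate.

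Compared with the work cited above, the result has the following features.
\begin{itemize}
\item It applies to all gaps, and the disorder is neither small nor large.
\item The operator may be a system of any order with measurable coefficients. Its band edges may be degenerate, multiple or flat.
\item The perturbations may be non-monotone, non-linear, non-local, overlapping and of top order.
\item The random variables may be vectors, and need not have a density.
\end{itemize}

\section{Model and main results}

Let $d\ge d_1\ge1$ and $\G:=\ZZ^{d_1}\times\{0\}\subset\RR^d$; any other lattice is reduced to this one by a linear change of variables. On $\G$ we use the maximum norm, and we put $\G_L(k):=\{l\in\G:|l-k|\le L\}$, $\G_L:=\G_L(0)$. Let $\Pi\subseteq\RR^d$ be a non-empty $\G$-invariant open set whose cell
$\square:=\Pi\cap\big([-\tfrac12,\tfrac12)^{d_1}\times\RR^{d-d_1}\big)$
is bounded. We write $\chi_k$ for the indicator function of $\square+k$, and $\chi_X:=\sum_{k\in X}\chi_k$. A function $w$ on $\G$ is identified with the operator of multiplication by $\sum_kw(k)\chi_k$. The shifts are $(\cS(k)u)(x):=u(x-k)$.

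Fix $m\ge1$ and let $\cV$ be the closure of $C_0^\infty(\Pi)$ in $W_2^m(\Pi)$. Functions may take values in a finite-dimensional space, in which case the coefficients below are matrices. We use the isometry
\[
\cJ\colon\cV\to\fK:=\bigoplus_{|\alpha|\le m}L_2(\Pi),\qquad \cJ u:=(\partial^\alpha u)_{|\alpha|\le m}.
\]
Let $A=(A_{\alpha\beta})_{|\alpha|,|\beta|\le m}$ be a bounded, measurable, $\G$-periodic Hermitian matrix function, acting in $\fK$ by multiplication. We fix $\e_0>0$, not necessarily small, and an integer $r\ge1$, and assume the following.

\begin{itemize}
\item[(A1)] The random variables $\om_k\in\RR^n$, $k\in\G$, are independent with law $\mu$. The set $K:=\supp\mu$ is compact and convex and has $0$ in its interior. For some $\varkappa\in(0,1]$, every ball of radius $s$ has $\mu$-measure at most $Cs^{n-1+\varkappa}$.
\item[(A2)] For $t=(t_j)_{j\in\G_r}$ in a neighbourhood of $(\e_0K)^{\G_r}$ we are given bounded self-adjoint operators $\cL(t)=\chi_{\G_r}\cL(t)\chi_{\G_r}$ in $\fK$, and $t\mapsto\cL(t)$ is $C^2$ in the operator norm.
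\end{itemize}
For $n=1$, (A1) says that $\mu$ is H\"older continuous and its support is an interval around $0$. A bounded density gives $\varkappa=1$ for every $n$. We put $\Om:=K^\G$ and $\PP:=\bigotimes_\G\mu$. For $\xi\in\e_0\Om$ and $u,v\in\cV$ let
\begin{equation}\label{form}
\fm_\xi(u,v):=(\cB(\xi)\cJ u,\cJ v)_{\fK},\qquad
\cB(\xi):=A+\sum_{k\in\G}\cS(k)\,\cL\big((\xi_{k+j})_{j\in\G_r}\big)\,\cS(-k).
\end{equation}
The last assumption is ellipticity.
\begin{itemize}
\item[(A3)] There are $c_0,C_0>0$ with $\fm_\xi(u,u)\ge c_0\|\cJ u\|^2-C_0\|u\|^2$ for all $\xi\in\e_0\Om$, $u\in\cV$.
\end{itemize}
Let $\Op(\xi)$ be the self-adjoint operator in $L_2(\Pi)$ associated with the closed form $\fm_\xi$. We study
\[
\Op_\e(\om):=\Op(\e\om),\qquad 0\le\e<\e_0 .
\]
The operator $\Op_0$ is periodic. If $\cL(0)=0$, it is $\sum(-1)^{|\alpha|}\partial^\alpha A_{\alpha\beta}\partial^\beta$ with Dirichlet conditions. Assumptions (A1)--(A3) are in force throughout. The first theorem describes the spectrum as a set.

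\begin{theorem}\label{th:edges}
Almost surely $\sigma(\Op_\e(\om))=\Sigma_\e:=\bigcup_{\xi\in\e\Om}\sigma(\Op(\xi))$. Let $(\Lambda_-,\Lambda_+)$, $\Lambda_-\ge-\infty$, be a component of $\RR\setminus\sigma(\Op_0)$. There is $\e_1\in(0,\e_0]$ such that $(\Lambda_-,\Lambda_+)\setminus\Sigma_\e$ is a non-empty interval $(E_-(\e),E_+(\e))$ for $\e<\e_1$, and is empty for $\e_1\le\e<\e_0$. The finite endpoints $E_\pm(\e)$ are monotone and locally Lipschitz, and the speed
\[
v_\pm(\e):=\lim_{s\downarrow0}\frac{|E_\pm(\e)-E_\pm(\e-s)|}{s}
\]
exists for every $\e\in(0,\e_1)$. The set $\{E_\pm(\e):v_\pm(\e)=0\}$ has Hausdorff dimension at most $1/2$.
\end{theorem}

Thus every \emph{edge} of $\Sigma_\e$, that is, every finite endpoint of a component of $\RR\setminus\Sigma_\e$, is one of the numbers $E_\pm(\e)$. We call it \emph{moving} if $v_\pm(\e)>0$.

We say that $\Op_\e$ is \emph{localized} in an open interval $I$ if, almost surely, its spectrum in $I$ is pure point with exponentially decaying eigenfunctions, and if for some $C,c>0$
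\begin{equation}\label{dynloc}
\EE\Big(\sup_f\big\|\chi_k f(\Op_\e(\om))\chi_l\big\|\Big)\le C\exp\big(-c|k-l|^{1/16}\big),\qquad k,l\in\G.
\end{equation}
The supremum is over Borel functions with $|f|\le 1_I$, so it includes $f(E)=e^{-\iu tE}1_I(E)$ for all times $t$. Our main result is the following.

\begin{theorem}\label{th:main}
Let $E_*$ be a moving edge of $\Sigma_{\e_*}$. There is an open interval $I\ni E_*$ such that $\Op_\e$ is localized in $I$ for all $\e$ in a neighbourhood of $\e_*$.
\end{theorem}

The set $I\cap\Sigma_{\e_*}$ contains an interval, because $\Sigma_{\e_*}$ fills the segment between $E_*$ and $\Lambda_\pm$. Combining the two theorems gives a statement with no hypothesis beyond (A1)--(A3).

\begin{corollary}\label{c:ae}
There is a set $\mathcal N\subset\RR$ of Hausdorff dimension at most $1/2$, independent of $\e$, with the following properties.
\begin{itemize}
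\item[(i)] For every $\e$, the operator $\Op_\e$ is localized near each edge of $\Sigma_\e$ which is not in $\mathcal N$.
\item[(ii)] Let $E\notin\sigma(\Op_0)\cup\mathcal N$ belong to some $\Sigma_\e$, and let $\e(E)$ be the least such $\e$. Then there is $b>0$ such that $\Op_\e$ is localized in $(E-b,E+b)$ whenever $|\e-\e(E)|<b$.
\end{itemize}
\end{corollary}

In the following situations there are no exceptional edges. Let $\Lambda_0=\Lambda_\pm$ be an edge of $\sigma(\Op_0)$. A Bloch function at $\Lambda_0$ is a weak solution of $\Op_0\Psi=\Lambda_0\Psi$, locally in $\cV$, with $\Psi(\cdot+k)=e^{\iu\theta\cdot k}\Psi$ for some real $\theta$ and $\|\Psi\|_{L_2(\square)}=1$. Its first order coefficient is the linear form
\[
\Lambda_1(\zeta):=\frac{d}{ds}\big(\cL(s\zeta,\dots,s\zeta)\cJ\Psi,\cJ\Psi\big)\Big|_{s=0},\qquad\zeta\in\RR^n.
\]

\begin{corollary}\label{c:crit}
The edge $E_\pm(\e)$ is moving, and hence localized, in each of these cases.
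\begin{itemize}
\item[(i)] $\Lambda_1\not\equiv0$ for at least one Bloch function at $\Lambda_0$, and $\e>0$ is small.
\item[(ii)] $s^{-2}|E_\pm(s)-\Lambda_0|$ has a limit in $(0,\infty]$ as $s\to0$, and $\e>0$ is small.
\item[(iii)] The edge is $\inf\Sigma_\e$, it lies below $\Lambda_0$, and $t\mapsto(\cL(t)\cJ u,\cJ u)$ is concave for all $u\in\cV$.
\item[(iv)] The edge is $\inf\Sigma_\e$, the Hessian of $t\mapsto(\cL(t)\cJ u,\cJ u)$ at $t=0$ is non-positive for all $u\in\cV$, $\inf\Sigma_s\le\Lambda_0-cs^2$ for small $s$, and $\e>0$ is small.
\end{itemize}
\end{corollary}

\begin{remark}
We make no assertion about edges of speed zero, and an edge may rest during a whole interval of values of $\e$. Section~\ref{s:ex} shows that such edges need not be localized. We also give no useful bound on the length of $I$, whereas \cite{Kl02,BTV} determine its order in $\e$ in their settings.
\end{remark}

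Theorem~\ref{th:main} rests on two estimates. Define the \emph{depth} of a point $\zeta\in K$ by
\[
\tau(\zeta):=\max\{s\in[0,1]:\zeta\in(1-s)K\}.
\]
Call a bounded function $w\colon\G\to(0,\infty)$ \emph{$\delta$-slow} if $w(k)\le e^{\delta|k-l|}w(l)$ for all $k,l$. In the next two theorems $E_\pm(\e_*)$ is a moving edge, $\e$ is sufficiently close to $\e_*$, and $E_\e:=E_\pm(\e)$. The constants do not depend on $\e$.

\begin{theorem}\label{th:hardy}
Fix $E_\circ\in(E_-(\e_*),E_+(\e_*))$. There are $\delta,c>0$ such that
\begin{equation}\label{hardy}
|E_\e-E_\circ|^{-1}\mp(\Op_\e(\xi)-E_\circ)^{-1}\ \ge\ c\,w^{3/2}
\end{equation}
for every $\xi\in\Om$ and every $\delta$-slow $w$ with $w(k)\le\tau(\xi_k)$ for all $k\in\G$.
\end{theorem}

The left side of (\ref{hardy}) is at most $C|\Op_\e(\xi)-E_\e|$. At the bottom of the spectrum we thus obtain $\Op_\e(\xi)\ge\inf\Sigma_\e+cw^{3/2}$.

For $X\subset\G$ let $\xi^X$ be the configuration equal to $\xi$ on $X$ and to $0$ elsewhere.

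\begin{theorem}\label{th:wegner}
There are $b,C>0$ such that for every finite $X\subset\G$ the spectrum of $\Op_\e(\om^X)$ in $[E_\e-b,E_\e+b]$ consists of at most $C|X|$ eigenvalues, counted with multiplicity, and
\[
\PP\big(\dist(E,\sigma(\Op_\e(\om^X)))\le\eta\big)\le C|X|^{n+5}\eta^{\varkappa}\qquad\text{for } |E-E_\e|\le b,\ \eta>0 .
\]
\end{theorem}

\section{Examples}\label{s:ex}

The first example is the alloy-type operator
\[
\Op_\e(\om)=-\Delta+V_0+\e\sum_{k\in\G}\om_kW(\cdot-k),
\]
where $V_0$ is bounded and periodic, and $W$ is any bounded real function of compact support. Here $\e_0$ is arbitrary, so Corollary~\ref{c:ae} applies to all gaps at all couplings. A given band edge is localized for all small $\e>0$ as soon as $\int W|\Psi|^2\ne0$ for one Bloch function at that edge.

The same holds for the magnetic operator
\[
\Op_\e(\om)=\Big(\iu\nabla+a_0+\e\sum_{k\in\G}\om_ka(\cdot-k)\Big)^2+V_0
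\]
with $a_0$ bounded and periodic and $a$ bounded of compact support. Now $\cL(t)$ is multiplication by the change of the coefficient matrix on $\square$, which involves finitely many variables. The condition for small $\e$ is $\RE\int\overline\Psi\,a\cdot(\iu\nabla+a_0)\Psi\ne0$. So one non-zero diagonal entry of the matrix in \cite{GHK} suffices, and the assumptions made there on the band edge are not needed.

The displacement model $-\Delta+\sum_kW(\cdot-k-\e\om_k)$ with $W\in C_0^2(\RR^d)$ is covered with $n=d$ and any $\e_0$. So is every uniformly elliptic form whose coefficients on each cell are $C^2$ functions of the neighbouring variables, with values in $L_\infty$. This includes elastic media and plates. It also includes waveguides with smoothly deformed boundaries, after they are mapped onto a periodic domain.

Next consider the abstract perturbations of \cite{BHV}, with a bounded cell and a $C^2$ dependence on the parameter. They are given by symmetric operators from a subspace of $W_2^{2m}(\square)$ to $L_2(\square)$. The form of such an operator is bounded on $\mathfrak D(\Op_0)\times L_2(\Pi)$ and on $L_2(\Pi)\times\mathfrak D(\Op_0)$, hence on $\cV\times\cV$ by interpolation. It does not change if its arguments are multiplied by a cut-off function equal to one on the cell. It is therefore bounded by $C\|\chi_{\G_r}\cJ u\|\,\|\chi_{\G_r}\cJ v\|$ for some $r$, and the Riesz theorem gives (A2). Assumption (A3) holds for small $\e_0$. The linear expansion found in \cite{BHV} falls under Corollary~\ref{c:crit}(i), and the quadratic expansion of \cite[Corollary~2.4]{BHV} under (iv). The latter includes $K=[-1,1]$, a case left open in \cite{BTV}.

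We end with examples which explain the form of the results.

\emph{A resting edge need not be localized.} Let $\Op_\e(\om)=-\nabla\cdot(1+\e\sum_k\om_k\chi_k)\nabla$ in $\RR^d$, so that $\inf\Sigma_\e=0$. If (\ref{dynloc}) held near $0$, then $e^{-t\Op_\e}1_I(\Op_\e)\chi_0\to0$ in $L_1$ as $t\to\infty$, by dominated convergence. The rest of $e^{-t\Op_\e}\chi_0$ is exponentially small in $L_2$. But the integral of $e^{-t\Op_\e}\chi_0$ over $\{|x|\le t\}$ tends to $1$, by conservation of mass and the Gaussian heat kernel bound.

\emph{Nor should it suffice that the edge has moved earlier.} Let $h_\e(\om)$ be an alloy-type operator and $E\notin\sigma(h_0)$. The operator $(h_\e(\om)-E)^2$ belongs to our class, with $m=2$. Its lowest edge is positive at first, and rests at $0$ once $E$ has entered the spectrum of $h_\e$. Localization at all such edges would make $h_\e$ pure point on all of $\RR\setminus\sigma(h_0)$, at every coupling and in every dimension.

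\emph{Assumption (A1) cannot be dropped.} If $\om_k=\pm1$, then $-\Delta-\sum_k(\e\om_k)^2\chi_k=-\Delta-\e^2$ has a moving edge and absolutely continuous spectrum.

\emph{A moving edge need not have a Lifshitz tail.} Let $\Pi$ be a periodic union of disjoint balls, with the potential $\e\om_k$ on the $k$-th ball and $\mu$ uniform. The integrated density of states then vanishes linearly at $\inf\Sigma_\e$.

\section{Motion of the edges: Proof of Theorem~\ref{th:edges}}

Below, energies range over a bounded set, and $C,c$ denote positive constants independent of the configuration. Put $R:=2r$. By (A2), $\chi_k\cB(\xi)\chi_l=0$ for $|k-l|>R$, the operator $\cB(\xi)\chi_k$ depends only on the restriction of $\xi$ to $\G_R(k)$, and $\|\cB(\xi)-\cB(\xi')\|\le C\|\xi-\xi'\|_\infty$.

We regard $\Op(\xi)=\cJ^*\cB(\xi)\cJ$ also as a map $\cV\to\cV^*$. For $E\notin\sigma(\Op(\xi))$ we introduce the bounded operator
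\[
\cG(\xi,E):=\cJ(\Op(\xi)-E)^{-1}\cJ^*\quad\text{in }\fK .
\]
If $\cP\colon\fK\to L_2(\Pi)$ selects the component $\alpha=0$, then $\cP\cG\cP^*$ is the usual resolvent. Moreover,
\begin{equation}\label{resid}
\cG(\xi,E)-\cG(\xi',E)=\cG(\xi,E)\big(\cB(\xi')-\cB(\xi)\big)\cG(\xi',E).
\end{equation}
The first lemma collects standard facts, among them the Combes--Thomas estimate \cite{CT}.

\begin{lemma}\label{l:basic}
(a) Let $\dist(E,\sigma(\Op(\xi)))\ge\eta$, $0<\eta\le1$. Then $E\notin\sigma(\Op(\xi'))$ for $\|\xi-\xi'\|_\infty\le c\eta$, and
\[
\|\cG(\xi,E)\|\le C\eta^{-1},\qquad\|\chi_k\cG(\xi,E)\chi_l\|\le C\eta^{-1}e^{-c\eta|k-l|}.
\]
(b) For a bounded interval $I$, the Hilbert--Schmidt norm of $\chi_k\cJ1_I(\Op(\xi))$ is bounded uniformly in $k$ and $\xi$.
\end{lemma}

\begin{proof}
(a) The norm of $\cV$ is equivalent to $\|(\Op(\xi)+C_0)^{1/2}u\|$. Hence $(\Op(\xi)-E)^{-1}\colon\cV^*\to\cV$ has norm at most $C/\eta$, and the first two claims follow. Let $\rho$ be a smoothing of $x\mapsto\min\{|x-l|,|k-l|\}$, the distance being taken in the first $d_1$ variables. For $0<s\le1$ we have $\cJ e^{\pm s\rho}=e^{\pm s\rho}(1+O(s))\cJ$ by the Leibniz rule, and $e^{s\rho}\cB e^{-s\rho}=\cB+O(s)$ since $\cB$ has finite range. So $e^{s\rho}\Op e^{-s\rho}=\Op+O(s)$ as maps $\cV\to\cV^*$. For $s=c\eta$ a Neumann series gives $\|e^{s\rho}\cG e^{-s\rho}\|\le C/\eta$, which implies the last claim.

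(b) Let $T:=(\Op(\xi)+C_0)^{-1}$. For a cube $Q$, the embedding $\mathring W_2^m(Q)\to L_2(Q)$ is in the Schatten class of order $d+1$. Using a cut-off function and (a), we see that $\chi_kT\chi_l$ has norm at most $Ce^{-c|k-l|}$ in this class. By H\"older's inequality the trace of $\chi_kT^{d+1}\chi_k$ is uniformly bounded, and hence so is the Hilbert--Schmidt norm of $\chi_k1_I(\Op)$. It remains to write $\chi_k\cJ1_I(\Op)=\sum_l\chi_k\cJ T\chi_l\,1_I(\Op)(\Op+C_0)$ and to use (a) again.
\end{proof}

We call $u\in\cV$ an \emph{$E$-solution in $\G_L(k)$} for the configuration $\xi$ if $\fm_\xi(u,v)=E(u,v)$ for all $v\in\cV$ with $\cJ v=\chi_{\G_L(k)}\cJ v$. This notion involves $\xi$ only on $X:=\G_{L+R}(k)$. Let $\vp$ be a smooth function, with derivatives bounded independently of $L$, which equals one on the cells of $\G_{L-1}(k)$ and vanishes outside those of $\G_L(k)$. Then $\cJ\vp=Z\cJ$ with a bounded matrix function $Z$. Testing the equation with $\vp v$, we get
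\begin{equation}\label{comm}
(\Op(\xi^X)-E)\vp u=\cJ^*\cC\cJ u,\qquad\cC:=\cB(\xi)Z-Z^*\cB(\xi).
\end{equation}
The block $\chi_y\cC\chi_z$ vanishes unless $|y-z|\le R$ and both $y,z$ lie in the shell
\[
\partial\G_L(k):=\{l\in\G:L-R\le|l-k|\le L+R\}.
\]

We turn to Theorem~\ref{th:edges}. The formula for $\Sigma_\e$ is obtained as in \cite{KM,BHV}. Almost surely the shifts of $\om$ are dense in $\Om$ for the product topology. By (\ref{resid}), pointwise convergence of configurations implies strong resolvent convergence, under which the spectrum cannot expand. So for such $\om$ we have $\sigma(\Op(\xi))\subseteq\sigma(\Op_\e(\om))$ for all $\xi\in\e\Om$. In particular $\Sigma_\e$ is closed, and it increases with $\e$.

Let $E'<E''$ lie in $(\Lambda_-,\Lambda_+)\setminus\Sigma_\e$, and let $\xi\in\e\Om$. The spectral projection of $\Op(s\xi)$ onto $(E',E'')$ is norm continuous in $s\in[0,1]$ and vanishes for $s=0$, hence for $s=1$. Therefore $(\Lambda_-,\Lambda_+)\setminus\Sigma_\e$ is an open interval. By Lemma~\ref{l:basic}(a), the values of $\e$ for which it is non-empty form an interval $[0,\e_1)$.

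Now fix a finite edge $E_\pm$, a number $\bar\e\in(0,\e_1)$ and an energy $E_\circ\in(E_-(\bar\e),E_+(\bar\e))$. For $\xi\in\bar\e\Om$ and $\e\le\bar\e$ put
\begin{equation}\label{Phi}
\cR(\xi):=\pm(\Op(\xi)-E_\circ)^{-1},\qquad
\Phi(\e):=\sup_{\xi\in\e\Om}\sup\sigma(\cR(\xi))=|E_\pm(\e)-E_\circ|^{-1}.
\end{equation}
By Lemma~\ref{l:basic} and (\ref{resid}) there is $\nu\in(0,\frac12]$ such that
\begin{equation}\label{decay}
\|\chi_k\cG(\xi,E_\circ)\chi_l\|\le Ce^{-5\nu|k-l|},\qquad\|\cR(\xi)-\cR(\xi')\|\le C\|\xi-\xi'\|_\infty .
\end{equation}

\begin{lemma}\label{l:convex}
Let $\xi,\xi'\in\bar\e\Om$ and $|\xi_k-\xi'_k|\le w(k)$, where $w$ is $\nu$-slow. Then for $\theta\in[0,1]$
\[
\cR(\theta\xi+(1-\theta)\xi')\le\theta\cR(\xi)+(1-\theta)\cR(\xi')+C\theta(1-\theta)w^2 ,
\]
with $C$ independent of $w$.
\end{lemma}

\begin{proof}
Evaluate $\cB$ and $\cG=\cG(\cdot,E_\circ)$ at $\theta\xi+(1-\theta)\xi'$, and let dots denote derivatives in $\theta$. By (A2), $\|\dot\cB f\|\le C\|wf\|$ and $|(\ddot\cB f,f)|\le C\|wf\|^2$. By (\ref{decay}) and the Schur test, $\|w\cG f\|\le C\|wf\|$. Since $\ddot\cG=2\cG\dot\cB\cG\dot\cB\cG-\cG\ddot\cB\cG$, we obtain $|(\ddot\cG f,f)|\le C\|wf\|^2$. Take $f=\cP^*u$ and integrate twice.
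\end{proof}

The function $\Phi$ is non-decreasing and Lipschitz. Lemma~\ref{l:convex} with constant $w$ shows that $\Phi(\e)+M\e^2$ is convex on $[0,\bar\e]$ for some $M$. So the left derivative $\Phi'_-$ exists everywhere on $(0,\bar\e]$ and has finite total variation $V$, and $v_\pm=\Phi'_-/\Phi^2$.

Divide $(0,\bar\e]$ into $N$ equal intervals and let $V_i$ be the variation of $\Phi'_-$ on the $i$-th one. If that interval contains a zero of $\Phi'_-$, its image under $\Phi$ has length at most $V_i\bar\e/N$. Since $\sum_i(V_i\bar\e/N)^{1/2}\le(V\bar\e)^{1/2}$, the set $\Phi(\{\Phi'_-=0\})$ has finite $\frac12$-dimensional Hausdorff measure. Using (\ref{Phi}) and letting $\bar\e\uparrow\e_1$ along a sequence, we complete the proof of Theorem~\ref{th:edges}.

\medskip
In the rest of this section we derive the corollaries from Theorem~\ref{th:main}.

\begin{proof}[Proof of Corollary~\ref{c:ae}]
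If a gap closes at $\e_1<\e_0$, then it is bounded by (A3), and $E_+(\e)-E_-(\e)\to0$ as $\e\uparrow\e_1$ by Lemma~\ref{l:basic}(a). So it closes at a single energy. Let $\mathcal N$ consist of these energies, the edges of $\sigma(\Op_0)$, and the sets $\{E_\pm(\e):v_\pm(\e)=0\}$, for all of the countably many gaps. Then (i) is clear. In (ii), the least value $\e(E)$ exists by Lemma~\ref{l:basic}(a). It is smaller than $\e_1$ because $E\notin\mathcal N$. By continuity $E=E_\pm(\e(E))$, and this edge is moving.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:crit}]
(ii) The quotient $(\Phi(\e)-\Phi(0))/\e^2$ has a limit $a\in(0,\infty]$. By convexity,
\[
\Phi'_-(\e)\ge\frac{\Phi(\e)-\Phi((1-s)\e)}{s\e}-Ms\e,\qquad0<s\le1.
\]
If $a=\infty$, take $s=1$. Otherwise the right side equals $\e\big(a(2-s)-Ms+o(1)\big)$, and we fix a small $s$.

(i) Let $u_L:=\vp\Psi/\|\vp\Psi\|$, with $\vp$ as in (\ref{comm}). That identity shows that $(\Op_0-\Lambda_0)u_L\to0$ in $\cV^*$ as $L\to\infty$. Hence $(\Op_0-E_\circ)^{-1}u_L-(\Lambda_0-E_\circ)^{-1}u_L\to0$ in $\cV$. For the constant configuration $\xi\equiv\zeta\in K$, formula (\ref{resid}) gives
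\[
\Phi(\e)\ge\limsup_{L\to\infty}(\cR(\e\xi)u_L,u_L)=\Phi(0)\mp\e\,\Phi(0)^2\Lambda_1(\zeta)+O(\e^2).
\]
As $\Lambda_1$ takes both signs on $K$, (ii) applies with an infinite limit.

(iii), (iv) By (A3), $\inf\Sigma_s$ is the infimum of $\fm_{s\xi}(u,u)$ over $\xi\in\Om$ and $u$ with $\|u\|=1$, $\|\cJ u\|\le C$. On $[0,\e]$ the second derivatives of these functions of $s$ are at most $2M_\e$, where $M_\e=0$ in case (iii) and $M_\e\to0$ as $\e\to0$ in case (iv). Thus $\inf\Sigma_s-M_\e s^2$ is concave on $[0,\e]$, and $v_+(\e)\ge(\Lambda_0-\inf\Sigma_\e)/\e-M_\e\e>0$.
\end{proof}

\section{A Hardy-type inequality: Proof of Theorem~\ref{th:hardy}}

From now on $E_\pm(\e_*)$ is a moving edge. Given $E_\circ$, choose $\bar\e\in(\e_*,\e_1)$ with $E_\circ\notin\Sigma_{\bar\e}$. We consider $\e$ near $\e_*$ and write
\[
\cA(\xi):=\Phi(\e)-\cR(\e\xi)=F(\Op_\e(\xi)),\qquad F(E):=\Phi(\e)\mp(E-E_\circ)^{-1}.
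\]
This is the left side of (\ref{hardy}). The function $F$ is a M\"obius map with $F(E_\e)=0$. The operator $\cA(\xi)$ is defined whenever all $\xi_k$ lie in a fixed open convex neighbourhood $K'$ of $K$.

Since $\Phi'_-(\e_*)>0$, there is $c_1>0$ such that $\Phi(\e_*)-\Phi((1-\delta)\e_*)\ge2c_1\delta$ for all small $\delta\in(0,\nu]$. For each such $\delta$, and all $\e$ in a neighbourhood of $\e_*$ depending on $\delta$, we get from (\ref{Phi})
\begin{equation}\label{open}
\cA(\xi)\ge0,\qquad\cA((1-\delta)\xi)\ge c_1\delta\qquad\text{for all }\xi\in\Om .
\end{equation}
In this section the constants $C$ do not depend on $\delta$.

Let $\xi$ and $w$ be as in the theorem; note that $w\le1$. For $\theta\in(0,\frac12]$ we introduce the $\delta$-slow function $s_\theta:=\min\{1,w/\theta\}$ and two configurations
\[
\xi'_k:=(1-\delta s_\theta(k))\,\xi_k,\qquad\xi''_k:=\Big(1+\frac{\theta\delta}{1-\theta}s_\theta(k)\Big)\xi_k .
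\]
Then $\xi=\theta\xi'+(1-\theta)\xi''$ and $|\xi'_k-\xi''_k|\le C\delta s_\theta(k)$. Clearly $\xi'\in\Om$. Also $\xi''\in\Om$, because
\[
\frac{\theta\delta}{1-\theta}s_\theta(k)\le\theta s_\theta(k)\le w(k)\le\tau(\xi_k)
\]
and $(1+\tau)(1-\tau)\le1$. Hence $\cA(\xi'')\ge0$, and Lemma~\ref{l:convex} gives
\begin{equation}\label{step1}
\cA(\xi)\ge\theta\cA(\xi')-C\theta\delta^2s_\theta^2 .
\end{equation}

We bound $\cA(\xi')$ from below by an IMS localization. Let
\[
\vartheta(k):=\frac\pi2\min\Big\{1,\max\Big\{0,\log_2\frac{w(k)}{2\theta}\Big\}\Big\},\qquad p:=\sin\vartheta,\quad q:=\cos\vartheta .
\]
Thus $p=0$ where $w\le2\theta$, $p=1$ where $w\ge4\theta$, and $p\le s_\theta$. We have
\[
\cA(\xi')-p\cA(\xi')p-q\cA(\xi')q=\sum_{k,l}\big(1-\cos(\vartheta(k)-\vartheta(l))\big)\chi_k\cA(\xi')\chi_l .
\]
The scalar coefficient is at most $C\delta^2|k-l|^2$. It vanishes unless $w(k)$ or $w(l)$ exceeds $2\theta$. In that case one of $s_\theta(k),s_\theta(l)$ equals one, so $1\le e^{\delta|k-l|}s_\theta(k)s_\theta(l)$. By (\ref{decay}) and the Schur test, the sum is therefore bounded below by $-C\delta^2s_\theta^2$. Moreover $q\cA(\xi')q\ge0$.

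The configurations $\xi'$ and $(1-\delta)\xi$ differ only on $\{w<\theta\}$. This set has distance at least $\delta^{-1}\ln2$ from $\supp p$. By (\ref{resid}) and (\ref{decay}),
\[
\big\|\chi_{\supp p}\big(\cA(\xi')-\cA((1-\delta)\xi)\big)\big\|\le Ce^{-\nu\ln2/\delta}\le C\delta^2 .
\]
With (\ref{open}) this gives $p\cA(\xi')p\ge(c_1\delta-C\delta^2)p^2$. Inserting these bounds into (\ref{step1}), we obtain
\begin{equation}\label{step2}
\cA(\xi)\ge c_1\delta\,\theta\,\chi_{\{w\ge4\theta\}}-C\delta^2\,\theta\,\min\{1,w/\theta\}^2,\qquad0<\theta\le\tfrac12 .
\end{equation}

For a single $\theta$ the right side is negative where $w<4\theta$. This is cured by averaging over $\theta$. For $0<w\le1$,
\[
\int_0^{w/4}\theta^{1/2}\,d\theta=\frac{w^{3/2}}{12},\qquad
\int_0^\infty\theta^{1/2}\min\{1,w/\theta\}^2\,d\theta=\frac83\,w^{3/2}.
\]
So integrating (\ref{step2}) against $\theta^{-1/2}d\theta$ over $(0,\frac12]$ yields
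\[
\sqrt2\,\cA(\xi)\ge\Big(\frac{c_1\delta}{12}-\frac{8C\delta^2}{3}\Big)w^{3/2}.
\]
For small $\delta$ the bracket is positive, and Theorem~\ref{th:hardy} is proved.

\medskip
We record one more consequence of (\ref{open}). For $0<\eta\le\delta$ write $(1-\eta)\xi=(1-\theta)\xi+\theta(1-\delta)\xi$ with $\theta=\eta/\delta$. If $\delta$ is small, Lemma~\ref{l:convex} gives
\begin{equation}\label{dilate}
\cA((1-\eta)\xi)\ge\Big(1-\frac\eta\delta\Big)\cA(\xi)+\frac{c_1\eta}{2},\qquad\xi\in\Om .
\end{equation}
We now fix $\delta$, and the neighbourhood of $\e_*$, so that (\ref{hardy}) and (\ref{dilate}) hold. All later constants may depend on $\delta$, but are uniform in $\e$.

\section{Wegner estimate: Proof of Theorem~\ref{th:wegner}}

The idea of replacing monotonicity by a simultaneous dilation of all random variables is due to Klopp \cite{Kl95}; see also \cite{HK}. In our setting the effect of the dilation is given by (\ref{dilate}). Since $\mu$ need not have a density, we use the following lemma in place of an integration by parts with respect to $\mu$.

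\begin{lemma}\label{l:thin}
Let $f=f_1-f_2$, where $f_1,f_2$ are concave and $N$-Lipschitz on $K'$, and suppose that $f$ is $C_1$-Lipschitz, $C_1\ge1$. For $0<q\le1$ and $0<\eta\le\eta_0$, the set
\[
Y:=\{\zeta\in K:\ |f(\zeta)|\le C_1\eta,\ \ |f((1-\eta)\zeta)-f(\zeta)|\ge q\eta\}
\]
satisfies $\mu(Y)\le CNq^{-n-2}\eta^\varkappa$. Here $C$ and $\eta_0$ depend only on $C_1$, $K'$ and $\mu$.
\end{lemma}

\begin{proof}
Let $\zeta_1,\dots,\zeta_P$ be a maximal $\eta$-separated subset of $Y$. By (A1), $\mu(Y)\le CP\eta^{n-1+\varkappa}$. Let $Q_i$ be the ball around $\zeta_i$ of radius $(1+\max_{K}|\zeta|)\eta$. These balls have bounded overlap, and $|f|\le C_2\eta$ on them.

For almost every $h$ with $|h|\le q\eta/(4C_1)$,
\[
\frac{q\eta}2\le|f(\zeta_i+h-\eta\zeta_i)-f(\zeta_i+h)|\le C\eta\int_0^1|\nabla f(\zeta_i+h-s\eta\zeta_i)|\,ds .
\]
Squaring and integrating over $h$ gives $\int_{Q_i}|\nabla f|^2\ge cq^{n+2}\eta^n$.

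Fix $0\le\vp\in C_0^\infty(K')$ equal to one near $K$, and hence on all $Q_i$ if $\eta_0$ is small. The measures $\mathfrak m_j:=-\Delta f_j$ are non-negative, and $\int\vp\,d\mathfrak m_j=\int\nabla\vp\cdot\nabla f_j\le CN$. Let $g:=\max\{-C_2\eta,\min\{f,C_2\eta\}\}$. Then
\[
\int\vp|\nabla g|^2=\int\vp\,\nabla g\cdot\nabla f=\int\vp g\,d(\mathfrak m_1-\mathfrak m_2)-\int g\,\nabla\vp\cdot\nabla f\le CN\eta .
\]
As $g=f$ on each $Q_i$, we conclude that $Pq^{n+2}\eta^n\le CN\eta$.
\end{proof}

We first count eigenvalues. Since the edge is moving, $\dist(E_\e,\sigma(\Op_0))\ge c$. Let $u$ lie in the spectral subspace of $\Op_\e(\om^X)$ for $[E_\e-b,E_\e+b]$, and let $X'$ be the $R$-neighbourhood of $X$. The identity
\[
(\Op_0-E_\e)u=(\Op_\e(\om^X)-E_\e)u-\cJ^*\big(\cB(\e\om^X)-\cB(0)\big)\cJ u
\]
gives $\|u\|\le Cb\|u\|+C\|\chi_{X'}\cJ u\|$. For small $b$ the first term can be absorbed. Summing the squares over an orthonormal system and using Lemma~\ref{l:basic}(b), we see that the subspace has dimension at most $C|X|$.

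Let $\lambda_1(\xi)\le\lambda_2(\xi)\le\dots$ be the min-max values of $\cA(\xi)$. By (\ref{decay}) they are $C$-Lipschitz for the norm $\|\cdot\|_\infty$. By Ky Fan's principle, $S_j:=\lambda_1+\dots+\lambda_j$ is the infimum of $\sum_{i\le j}(\cA(\xi)u_i,u_i)$ over orthonormal systems. So by Lemma~\ref{l:convex}, as a function of one variable $\zeta=\xi_k\in K'$, the function $S_j-Cj|\zeta|^2$ is concave. Therefore $\lambda_j=S_j-S_{j-1}$ is, in each variable, a difference of two concave $Cj$-Lipschitz functions.

By the eigenvalue count there is $\lambda_*\in(0,c_1\delta/4]$ such that the spectrum of $\cA(\om^X)$ in $[0,\lambda_*]$ consists of at most $C|X|$ eigenvalues. Since $\cA(\om^X)\ge0$, they are its first min-max values. We decrease $b$ and assume, as we may, that $\eta\le b$. If $|E-E_\e|\le b$ and $\dist(E,\sigma(\Op_\e(\om^X)))\le\eta$, then for some $j\le C|X|$
\[
\lambda_j(\om^X)\le\lambda_*,\qquad|\lambda_j(\om^X)-F(E)|\le C\eta .
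\]
For this $j$, inequality (\ref{dilate}) gives $\lambda_j((1-\eta)\om^X)\ge\lambda_j(\om^X)+c_1\eta/4$.

Enumerate $X$, and let $\om^{(i)}$ be obtained from $\om^X$ by multiplying the first $i$ variables by $1-\eta$. Then for some $i$
\begin{equation}\label{hybrid}
\lambda_j(\om^{(i)})-\lambda_j(\om^{(i-1)})\ge\frac{c_1\eta}{4|X|},\qquad|\lambda_j(\om^{(i-1)})-F(E)|\le C\eta .
\end{equation}
Fix $i$, $j$ and all variables except the $i$-th one, which we call $\zeta$. Lemma~\ref{l:thin} applies to $f(\zeta):=\lambda_j(\om^{(i-1)})-F(E)$ with $N=C|X|$ and $q=c/|X|$. It shows that (\ref{hybrid}) has probability at most $C|X|^{n+3}\eta^\varkappa$. Summation over $i$ and $j$ completes the proof.

\section{Localization: Proof of Theorem~\ref{th:main}}

We first derive an initial length scale estimate from Theorem~\ref{th:hardy}, by Agmon's method \cite{Ag}. A path in $\G$ is a sequence of steps $\{y,z\}$ with $|y-z|=1$. Given $w$, assign to such a step the length $\min\{w(y),w(z)\}^{3/4}$, and let $d_w$ be the resulting path metric.

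\begin{lemma}\label{l:agmon}
Let $\xi,w$ be as in Theorem~\ref{th:hardy}, with $w_0:=\inf w>0$. If $|E-E_\e|\le cw_0^{3/2}$, then $E\notin\sigma(\Op_\e(\xi))$ and
\[
\|\chi_k\cG(\e\xi,E)\chi_l\|\le Cw_0^{-3/2}e^{-c\,d_w(k,l)}.
\]
\end{lemma}

\begin{proof}
Let $\rho(y):=s\min\{d_w(y,l),d_w(k,l)\}$ with $0<s\le\nu$. Joining $y$ to $z$ by $|y-z|$ steps, we find
\[
|\rho(y)-\rho(z)|\le s|y-z|\min\big\{1,\ e^{\delta|y-z|}w(y)^{3/4},\ e^{\delta|y-z|}w(z)^{3/4}\big\}.
\]
Hence $\cosh(\rho(y)-\rho(z))-1\le s^2|y-z|^2e^{3\nu|y-z|}w(y)^{3/4}w(z)^{3/4}$. With $\cA=\cA(\xi)$, the Schur test and (\ref{decay}) give
\[
\RE(e^\rho\cA e^{-\rho})-\cA=\sum_{y,z}\big(\cosh(\rho(y)-\rho(z))-1\big)\chi_y\cA\chi_z\ge-Cs^2w^{3/2}.
\]
Fix a small $s$. By (\ref{hardy}) and $|F(E)|\le C|E-E_\e|$, the real part of $e^\rho(\cA-F(E))e^{-\rho}$ is at least $cw_0^{3/2}$. So this operator has an inverse of norm at most $Cw_0^{-3/2}$. In particular $E\notin\sigma(\Op_\e(\xi))$. With $\cG_\circ:=\cG(\e\xi,E_\circ)$, the functional calculus gives
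\[
\cG(\e\xi,E)=\cG_\circ\pm\cG_\circ\cP^*(\cA-F(E))^{-1}\cP\cG_\circ .
\]
Since $\|e^\rho\cG_\circ e^{-\rho}\|\le C$, we obtain $\|e^\rho\cG(\e\xi,E)e^{-\rho}\|\le Cw_0^{-3/2}$.
\end{proof}

The set $\{\tau<s\}$ lies within distance $Cs$ of $\partial K$, so it is covered by $Cs^{1-n}$ balls of radius $s$. By (A1),
\begin{equation}\label{tail}
\mu(\{\tau<s\})\le Cs^\varkappa .
\end{equation}
For finite $X\subset\G$ we put
\begin{equation}\label{wX}
w(y):=\min\Big\{1,\ \min_{z\in X}\tau(\om_z)e^{\delta|y-z|}\Big\}.
\end{equation}
Almost surely this function is $\delta$-slow, and it satisfies $w(y)\le\tau(\om^X_y)$ for all $y$. A first passage percolation argument of the usual kind shows that $d_w$ grows linearly.

\begin{lemma}\label{l:perc}
There is $c>0$, independent of $X$, such that $\PP(d_w(k,l)\le c|k-l|)\le2e^{-c|k-l|}$.
\end{lemma}

\begin{proof}
Let $s\in(0,1)$. Call $z\in X$ \emph{shallow} if $\tau(\om_z)<s$, and then let $Q_z$ be the ball around $z$ of radius $r_z:=1+\delta^{-1}\ln(s/\tau(\om_z))$. Call a step \emph{short} if $w<s$ at one of its ends. Every short step is contained in some $Q_z$. Let $N$ be the least number of non-short steps in a path from $k$ to $l$, so that $d_w(k,l)\ge s^{3/4}N$.

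Follow an optimal path. On meeting a short step, choose a ball $Q_z$ containing it and jump to the last point of the path in $Q_z$. This produces distinct shallow sites $z_1,\dots,z_j$, $j\ge0$, such that, with $z_0:=k$ and $z_{j+1}:=l$,
\[
D:=\sum_{i=0}^j|z_{i+1}-z_i|\le N+2\sum_{i=1}^jr_{z_i}.
\]
Put $\beta:=\varkappa\delta/4$. By (\ref{tail}), $\EE\big(e^{2\beta r_z};\,z\text{ shallow}\big)\le Cs^\varkappa$. Using independence and $D\ge|k-l|$, we get
\[
\EE e^{-\beta N}\le\sum_{j\ge0}(Cs^\varkappa)^j\sum_{z_1,\dots,z_j}e^{-\beta D}
\le e^{-\beta|k-l|/2}\sum_{j\ge0}\Big(Cs^\varkappa\sum_{z\in\G}e^{-\beta|z|/2}\Big)^j .
\]
For small $s$ the last series is at most $2$. Hence $\PP(N\le|k-l|/4)\le2e^{-\beta|k-l|/4}$.
\end{proof}

The remainder is the multi-scale analysis of von Dreifus and Klein \cite{vDK}, with the radial iteration used by Chulaevsky \cite{Ch}, followed by the derivation of dynamical localization as in \cite{GK,Ch}. We give the details because our operators do not satisfy the usual hypotheses literally.

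Write $|u|_y:=\|\chi_y\cJ u\|$. Solutions now refer to the configuration $\e\om$. Let $\Op_{L,k}$ and $\cG_{L,k}(E)$ be the operators for the configuration $\e\om^X$ with $X=\G_{L+R}(k)$. If $u$ is an $E$-solution in $\G_L(k)$ and $E\notin\sigma(\Op_{L,k})$, then (\ref{comm}) gives
\begin{equation}\label{poisson}
|u|_y\le C\sum_{l\in\partial\G_L(k)}\|\chi_y\cG_{L,k}(E)\chi_l\|\ \max_{z\in\partial\G_L(k)}|u|_z,\qquad|y-k|<L .
\end{equation}
We call $\G_L(k)$ \emph{$(\gamma,E)$-regular} if every $E$-solution in it satisfies
\[
|u|_k\le e^{-\gamma L}\max_{z\in\G_{L+R}(k)}|u|_z ,
\]
and \emph{$(\gamma,E)$-singular} otherwise. This depends only on the variables in $\G_{L+R}(k)$. The events below are projections of Borel sets in Polish spaces, so they are measurable for the completion of $\PP$.

\begin{lemma}\label{l:msa}
There are $\gamma>0$ and $L_0$ such that, with $L_{j+1}:=L_j^2$ and $I_\e:=\{E:|E-E_\e|<e^{-2L_0^{1/4}}\}$,
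\begin{equation}\label{msa}
\PP\big(\exists E\in I_\e:\ \G_{L_j}(k)\text{ and }\G_{L_j}(l)\text{ are both $(\gamma,E)$-singular}\big)\le e^{-L_j^{1/8}}
\end{equation}
for all $j\ge0$ and $|k-l|\ge3L_j$.
\end{lemma}

\begin{proof}
Take $w$ from (\ref{wX}) with $X=\G_{L+R}(k)$. By (\ref{tail}) and Lemma~\ref{l:perc}, outside an event of probability $CL^{d_1}(e^{-\varkappa L^{1/4}}+e^{-cL})$ we have $\inf w\ge e^{-L^{1/4}}$, and $d_w(k,l)\ge cL$ for all $l\in\partial\G_L(k)$. By Lemma~\ref{l:agmon} and (\ref{poisson}) there is $\gamma_0>0$ such that, for large $L$, the box is then $(\gamma_0,E)$-regular for all $|E-E_\e|\le e^{-2L^{1/4}}$. So (\ref{msa}) holds for $j=0$ with the rate $\gamma_0$, for every large $L_0$.

Put $\gamma_{j+1}:=\gamma_j(1-L_j^{-1/4})$. For large $L_0$ we have $\gamma_j\ge\gamma:=\gamma_0/2$. We prove (\ref{msa}) with the rate $\gamma_j$ by induction. Let $\ell:=L_j$ and $L:=\ell^2$.

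Call $\G_L(k)$ \emph{$E$-resonant} if $\dist(E,\sigma(\Op_{L',k}))<e^{-\sqrt\ell}$ for some integer $1\le L'\le L$. Put $\varrho_i:=i(\ell+2R+1)$, and let $N\ge\ell-C$ be the largest integer with $\varrho_{N+1}\le L$. Call an index $1\le i\le N$ \emph{bad} if some box $\G_\ell(y)$ with $y\in\partial\G_{\varrho_i}(k)$ is $(\gamma_j,E)$-singular.

Suppose that $\G_L(k)$ is not $E$-resonant and has at most $\sqrt\ell$ bad indices. For an $E$-solution $u$ in it, let $M_i:=\max_{|y-k|<\varrho_i}|u|_y$. Always $M_i\le M_{i+1}$. If $i$ is not bad, then (\ref{poisson}) for $\G_{\varrho_i}(k)$, Lemma~\ref{l:basic}(a) and regularity give
\[
M_i\le CL^{d_1}e^{\sqrt\ell}e^{-\gamma_j\ell}M_{i+1}\le e^{2\sqrt\ell-\gamma_j\ell}M_{i+1}.
\]
Therefore
\[
|u|_k\le M_1\le e^{-(\ell-2\sqrt\ell)(\gamma_j\ell-2\sqrt\ell)}M_{N+1}\le e^{-\gamma_{j+1}L}M_{N+1},
\]
and $\G_L(k)$ is $(\gamma_{j+1},E)$-regular.

So if $\G_L(k)$ and $\G_L(l)$ are both $(\gamma_{j+1},E)$-singular for some $E\in I_\e$, then either both are $E$-resonant, or one of them has more than $\sqrt\ell$ bad indices.

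In the first case, some $\Op_{L',k}$ has spectrum within $2e^{-\sqrt\ell}$ of an eigenvalue of some $\Op_{L'',l}$ in $[E_\e-b,E_\e+b]$. These operators are independent. By both parts of Theorem~\ref{th:wegner}, this has probability at most $L^Ce^{-\varkappa\sqrt\ell}$.

In the second case, keep every third bad index. This gives at least $\sqrt\ell/3$ boxes of size $\ell$ which are singular at the same energy, and whose centres are at least $3\ell$ apart. From them we form $\lceil\sqrt\ell/10\rceil$ disjoint pairs. By independence and the induction hypothesis, this has probability at most
\[
2\Big((2L+1)^{2d_1}e^{-\ell^{1/8}}\Big)^{\lceil\sqrt\ell/10\rceil}\le e^{-\sqrt\ell}.
\]
For large $L_0$ the sum of the two bounds is less than $e^{-\ell^{1/4}}=e^{-L^{1/8}}$.
\end{proof}

We now show that $\Op_\e$ is localized in $I_\e$. This proves the theorem, because $L_0$ does not depend on $\e$ and $E_\e$ is continuous.

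Let $3L_j\le|k-l|<3L_{j+1}$, and suppose that the event in (\ref{msa}) does not occur. Let $X$ be a finite set containing $\G_{L_j+R}(k)$ and $\G_{L_j+R}(l)$. Let $\psi_i$ be orthonormal eigenfunctions spanning the spectral subspace of $\Op_\e(\om^X)$ for $I_\e$. Each $\psi_i$ is a solution in both boxes, and one of the boxes is regular at its energy. By Lemma~\ref{l:basic}(b), $\sum_i|\psi_i|_y^2\le C$ for every $y$. So for $|f|\le1_{I_\e}$ the Cauchy--Schwarz inequality gives
\[
\|\chi_kf(\Op_\e(\om^X))\chi_l\|\le\sum_i|\psi_i|_k|\psi_i|_l\le CL_j^{d_1}e^{-\gamma L_j}.
\]
As $X\uparrow\G$, strong resolvent convergence carries this bound over to $\Op_\e(\om)$ for continuous $f$ with compact support in $I_\e$. It extends to Borel $f$, since such continuous functions determine the total variation of a complex measure on an open set. (For the same reason the supremum in (\ref{dynloc}) can be taken over a countable family.) On the exceptional event the norm is at most one. Since $L_j\ge(|k-l|/3)^{1/2}$, we obtain (\ref{dynloc}).

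By (\ref{dynloc}), almost surely $\sum_k\sup_t\|\chi_ke^{-\iu t\Op_\e}1_{I_\e}(\Op_\e)\chi_l\|<\infty$ for all $l$. The operators $\chi_k1_{I_\e}(\Op_\e)$ are compact. So every vector $1_{I_\e}(\Op_\e)\chi_lu$ has a precompact orbit under the time evolution, and therefore lies in the pure point subspace. Thus the spectrum in $I_\e$ is pure point.

Finally, by (\ref{msa}) and the Borel--Cantelli lemma, the following holds almost surely. For each $k$, all large $j$, all $E\in I_\e$ and all $y$ with $3L_j\le|y-k|\le9L_{j+1}$, one of the boxes $\G_{L_j}(k)$, $\G_{L_j}(y)$ is $(\gamma,E)$-regular. Let $\psi$ be an eigenfunction with eigenvalue $E\in I_\e$, and choose $k$ with $|\psi|_k\ne0$. For large $j$ the box $\G_{L_j}(k)$ is singular, so all these boxes $\G_{L_j}(y)$ are regular. If $6L_j\le|l-k|\le6L_{j+1}$, we can start at $l$ and apply regularity at least $|l-k|/(4L_j)$ times without leaving this range of $y$. Hence
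\[
|\psi|_l\le e^{-\gamma|l-k|/4}\|\cJ\psi\|
\]
for all $l$ far from $k$. The proof of Theorem~\ref{th:main} is complete.

\end{document}
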